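\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\x}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Fano threefolds of index one]{Manin's conjecture for a family of Fano threefolds of index one and Picard rank one}
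\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational points on the Fano threefolds which parametrise conjugate orthogonal frames over a cubic field. Their Picard groups over $\Q$ are generated by the canonical class. We prove Manin's upper bound for all of them, a matching lower bound in the anisotropic case, and, for an infinite subfamily with the Euclidean height, the asymptotic formula with Peyre's constant and a power saving.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction}
Manin's conjecture \cite{FMT}, as refined by Peyre \cite{Pey}, says that a Fano variety of Picard rank $\rho$ should have asymptotically $cB(\log B)^{\rho-1}$ rational points of anticanonical height at most $B$, away from an exceptional set. In low dimension most proofs exploit a fibration or a contraction defined over the ground field. Heath-Brown and Loughran \cite{HBL} use one of each to settle the conjecture for Galois general quintic del Pezzo surfaces with a conic bundle. Such maps are also present for the split quintic surfaces of \cite{dlB,BD,BDW} and the quartic surface of \cite{dlBB}.

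For Fano threefolds, the conjecture is known for flag varieties \cite{FMT}, toric varieties \cite{BT}, compactifications of vector groups \cite{CLT}, many spherical varieties \cite{BBDG} and certain quadric bundles \cite{BBH}. The examples of Picard rank one among these all have index at least two. We know of no smooth Fano threefold with
\begin{equation}\label{prime}
\Pic X=\Z\cdot K_X
\end{equation}
for which it has been proved. Our purpose is to supply infinitely many.

Let $K$ be a cubic field and let $Q$ be a nonsingular ternary quadratic form over $\Q$, with bilinear form $Q(\cdot,\cdot)$. Write $\x^{(1)},\x^{(2)},\x^{(3)}$ for the conjugates of a vector $\x=(x_1,x_2,x_3)\in K^3$. We consider the subvariety
\begin{equation}\label{X}
X:\quad Q(\x^{(i)},\x^{(j)})=0\quad(1\le i<j\le3)\qquad\subset R_{K/\Q}\PP^2
\end{equation}
of the Weil restriction of the plane. It is a smooth Fano threefold of degree $30$ satisfying \eqref{prime}, as we show in Lemma \ref{geom}. In the classification of Kuznetsov and Prokhorov \cite{KP} it has type $X_{(2,2,2)}$. Let $U\subset X$ be the open set on which the three conjugates are linearly independent. The rational points outside $U$ are those of the conic $Q=0$, so that $U(\Q)=X(\Q)$ if $Q$ is anisotropic. For the height $H$ attached to an adelic metric on $-K_X$ we put
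\[N(H,B)=\#\{\x\in U(\Q):H(\x)\le B\}.\]
We begin with the order of magnitude.

\begin{theorem}\label{bounds}
For every $K$, $Q$ and $H$ we have $N(H,B)\ll B$. If $Q$ is anisotropic over $\Q$ and $X$ is everywhere locally soluble, then
\[B\ll N(H,B)\ll B\qquad(B\to\infty).\]
\end{theorem}

For sums of three squares we obtain the conjectured asymptotic formula.

\begin{theorem}\label{main}
Let $K$ be any totally real cubic field, let $Q=x_1^2+x_2^2+x_3^2$, and let $H$ be the anticanonical height
\[H(\x)=\frac{\|\x^{(1)}\|_2\,\|\x^{(2)}\|_2\,\|\x^{(3)}\|_2}{N(x_1\OO_K+x_2\OO_K+x_3\OO_K)}.\]
Then
\[\#\{\x\in X(\Q):H(\x)\le B\}=c_HB+O(B^{149/150}),\]
where $c_H>0$ is Peyre's constant, given by \eqref{peyre}.
\end{theorem}

The Galois action on $\Pic\overline X$ determines $K$, so these threefolds are pairwise non-isomorphic. No exceptional set is removed, and the proof is unconditional.

The group $G=\mathrm{SO}(Q)$ acts on $U$ transitively over $\overline\Q$, with stabiliser of order $4$. Manin's conjecture for homogeneous spaces has been studied by Gorodnik and Oh \cite{GO}, who count within each rational orbit; see also the recent preprint \cite{Hom}, which we do not use. Here there are infinitely many rational orbits, and the main term comes entirely from summing over them. We deal with this by moving the height. For $g\in G(\Ad)$ let $H_g$ be the height obtained by translating the $v$-adic metric by $g_v$, for each place $v$. It has the same Peyre constant as $H$, and $N(H_g,B)$ depends only on the coset $gG(\Q)$. Both theorems follow from the next result.

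\begin{theorem}\label{average}
For every $K$, $Q$ and $H$ we have
\[\frac1{\vol(G(\Ad)/G(\Q))}\int_{G(\Ad)/G(\Q)}N(H_g,B)\,\mathrm dg=c_HB+O(B^{149/150}).\]
\end{theorem}

In the situation of Theorem \ref{main} the integrand is constant, because $x_1^2+x_2^2+x_3^2$ is alone in its genus.

To prove Theorem \ref{average} we unfold the integral, as in Weil's treatment \cite{Weil} of Siegel's mass formula. The orbits correspond to those scaled trace forms of $K$ which are equivalent to $Q$. We detect them by quadratic symbols, as Guo \cite{Guo} and Friedlander and Iwaniec \cite{FI} did for diagonal conics. Hilbert reciprocity allows a switch to the complementary divisor, a device also used in \cite{HBL}. This doubles the main term, and the factor $2$ cancels the Tamagawa number of $G$. Our symbols pair an ideal with the conjugates of another, like the spin symbols of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. We estimate the bilinear sums which result by the use of H\"older's inequality found in \cite[\S21]{FI98}.

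These results fall short of the main open cases in three ways. They say nothing about cubic or quartic del Pezzo surfaces. Our threefolds have Picard rank one only over $\Q$: over $\overline\Q$ they all become the same threefold of rank $3$, a special member of its deformation family. Finally, we do not prove equidistribution, so for a general height we obtain Peyre's constant only on average.

\subsection{Notation and conventions}
Multiplying $Q$ by its determinant does not change $X$, so we assume that $\det Q$ is a square. We also write $Q$ for the matrix of the form. Let $d_K$ be the discriminant of $K$ and $\rho_K$ the residue of $\zeta_K$ at $1$. For a place $v$ of $\Q$ put $K_v=K\otimes\Q_v$, and let $n_v$ be the number of places of $K$ above $v$. For a prime $p$ put $\OO_p=\OO_K\otimes\Z_p$, let $r_p$ be the number of ideals of norm $p$, and set
\[\lambda_p=\prod_{\fp\mid p}(1-N\fp^{-1}),\qquad\lambda_\infty=1.\]
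Implied constants may depend on $K$, $Q$, the metric, and a small number $\ep>0$ whose value may change from line to line.

\section{Preliminaries}
We describe the geometry of $X$ and its rational orbits, compute the local densities, and record an estimate for character sums.

\subsection{Geometry}
Let $D(\x)$ be the determinant of $x_1,x_2,x_3$ with respect to a fixed integral basis of $K$. Up to sign it equals $d_K^{-1/2}\det(\x^{(1)},\x^{(2)},\x^{(3)})$. It is a section over $\Q$ of the line bundle $\OO(1,1,1)$, and $U$ is the set where $D\ne0$.

\begin{lemma}\label{geom}\hfill
\begin{enumerate}
\item $X$ is a smooth Fano threefold, with $-K_X=\OO(1,1,1)$ and $-K_X^3=30$.
\item The three hyperplane classes $h_i$ form a basis of $\Pic\overline X$, and \eqref{prime} holds.
\item The divisor of $D$ on $\overline X$ is a sum of three smooth surfaces.
\item $G(\overline\Q)$ acts transitively on $U(\overline\Q)$, with finite stabilisers.
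\end{enumerate}
\end{lemma}

\begin{proof}
Over $\overline\Q$ we may take $Q(\cdot,\cdot)$ to be the dot product, and regard the $\x^{(i)}$ as independent points of $\PP^2$. A linear relation between the differentials of the equations \eqref{X} is a triple $(t_1,t_2,t_3)$ such that $t_j\x^{(i)}+t_i\x^{(j)}=0$ for $i\ne j$. If one $t_i$ vanishes then all do. Otherwise the three vectors are proportional, and we may scale them to be equal. Then $t_i+t_j=0$ for all $i\neq j$, which is impossible. Thus $X$ is a smooth threefold. Adjunction gives $-K_X=h_1+h_2+h_3$, and the degree is
\[(h_1+h_2+h_3)^3(h_1+h_2)(h_1+h_3)(h_2+h_3)=30.\]

Let $W$ be the flag threefold $\x^{(1)}\cdot\x^{(2)}=0$. Then $\overline X$ is a divisor in the $\PP^1$-bundle $\x^{(1)}\cdot\x^{(3)}=0$ over $W$. Its equation is the restriction of $\x^{(2)}$ to the plane orthogonal to $\x^{(1)}$. This is a section of a rank two bundle on $W$, whose zero scheme is the smooth conic $\x^{(1)}\times\x^{(2)}=0$. Hence $\overline X$ is the blow-up of $W$ in this conic. We have $\x^{(1)}\times\x^{(2)}=e_3\x^{(3)}$, where the section $e_3$ cuts out the exceptional divisor, which is smooth of class $h_1+h_2-h_3$. So the $h_i$ form a basis of $\Pic\overline X$. Galois permutes them transitively, and (2) follows.

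Define $e_1,e_2$ by cyclic symmetry. The identity $(\mathbf u\times\mathbf v)\times(\mathbf v\times\mathbf w)=\det(\mathbf u,\mathbf v,\mathbf w)\mathbf v$ shows that $\det(\x^{(1)},\x^{(2)},\x^{(3)})=e_1e_2e_3$, proving (3). The square of this determinant is $\prod_i\x^{(i)}\cdot\x^{(i)}$. Hence $U(\overline\Q)$ is the set of orthonormal frames up to signs, proving (4).
\end{proof}

At a rational point outside $U$ we have $Q(\x)=0$. The conjugates then span a totally isotropic subspace, so they are proportional. Such a point is therefore a rational point of the conic, as claimed earlier.

\subsection{Peyre's constant}
By \eqref{prime} the effective cone constant is $\int_0^\infty e^{-t}\,\mathrm dt=1$. Since $\Pic\overline X$ is a permutation module, the cohomological constant is $1$, and its $L$-function is $\zeta_K$.

Fix an isomorphism $-K_X\cong\OO(1,1,1)$ over $\Q$. Then $\omega=1/D$ is a nowhere vanishing $3$-form on $U$. Put $H_v(\x)=\|D(\x)\|_v^{-1}$ for $\x\in U(\Q_v)$, so that
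\[H(\x)=\prod_vH_v(\x),\qquad H_g(\x)=\prod_vH_v(g_v\x).\]
Peyre's local measure is $\|D\|_v|\omega|_v$, and his constant is
\begin{equation}\label{peyre}
c_H=\rho_K\prod_v\lambda_v\tau_v,\qquad\tau_v=\int_{U(\Q_v)}H_v^{-1}\,|\omega|_v .
\end{equation}
For almost all $p$ the metric comes from the standard integral model. For such $p$ we have
\begin{equation}\label{index}
H_p(\x)=[\OO_pM:M],\qquad M=\Z_px_1+\Z_px_2+\Z_px_3\subset K_p.
\end{equation}
Indeed, if $\OO_p$ has volume $1$, then $|D(\x)|_p=\vol(M)$, and the model metric divides this by the volume of the ideal $\OO_pM$.

Since $G$ preserves the divisor of $\omega$ and has no characters, $\omega$ is $G$-invariant. Its pull-back under an orbit map $g\mapsto g\x$ is a bi-invariant form $\omega_G$ on $G$. By Lemma \ref{geom}(4) this is independent of $\x\in U(\overline\Q)$, and so is defined over $\Q$. We give $G(\Q_v)$ the measure $|\omega_G|_v$ and $G(\Ad)$ the product measure. The Tamagawa number of $G$ is $2$ (see \cite{Weil}), that is,
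\begin{equation}\label{tam}
\vol(G(\Ad)/G(\Q))=2.
\end{equation}

We now fix a finite set $S$ of places, containing $\infty$ and the primes dividing $2d_K$. We take it so large that the ring of $S$-integers of $K$ is principal, and that for $p\notin S$ we have $Q\in\mathrm{GL}_3(\Z_p)$, the formula \eqref{index}, and
\[\vol(G(\Z_p))=\gamma_p:=1-p^{-2}.\]

\subsection{Orbits and trace forms}
For $k=\Q$ or $k=\Q_v$ put $K_k=K\otimes k$ and
\[\GG(k)=K_k^\times/k^\times K_k^{\times2}.\]
We abbreviate these groups to $\GG$ and $\GG_v$. For $\eta\in K_k^\times$ define a quadratic form on $K_k$ by
\[F_\eta(y)=\Tr(\xi y^2),\qquad\xi=d_KN(\eta)\eta.\]
The class of $\xi$ modulo squares, and hence the equivalence class of $F_\eta$, depends only on the image of $\eta$ in $\GG(k)$. The determinant $d_KN(\xi)$ is a square.

\begin{lemma}\label{orbits}
The map $\x\mapsto Q(\x)$ induces a bijection from the set of $G(k)$-orbits on $U(k)$ to $\{\eta\in\GG(k):F_\eta\cong Q\}$. The stabilisers are trivial if $k=\Q$, and have order $2^{n_v-1}$ if $k=\Q_v$.
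\end{lemma}

\begin{proof}
Given $\x\in K_k^3$, let $A$ be the matrix whose rows are its conjugates. Then $\x$ represents a point of $U(k)$ if and only if $AQA^T$ is diagonal and invertible. On inverting, we see that this holds with $Q(\x)=\xi^{-1}$ if and only if
\begin{equation}\label{gram}
\bigl(\Tr(\xi x_ix_j)\bigr)_{i,j}=Q^{-1}.
\end{equation}
In that case $d_KN(\xi)$ is a square, so $\xi\equiv d_KN(\eta)\eta$ modulo squares, where $\eta=Q(\x)$. Since $Q^{-1}$ is equivalent to $Q$, the image of our map is as stated.

If two points have the same image, we may rescale them to have the same $\xi$. By \eqref{gram} they then differ by an element of $\mathrm O(Q)(k)=\pm G(k)$, so they lie in the same orbit. Finally, $g\x=c\x$ with $c\in K_k^\times$ forces $c^2=1$. Each such $c$ gives one element of $\mathrm O(Q)(k)$, of determinant $N(c)$, and exactly one of $\pm c$ has norm $1$.
\end{proof}

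Over $\Q_v$ there are two classes of ternary forms with square determinant, distinguished by the Hasse invariant \cite[Ch.~IV]{Serre}. Put $\sigma_v(\eta)=1$ if $F_\eta\cong Q$ over $\Q_v$, and $\sigma_v(\eta)=-1$ otherwise. Hilbert reciprocity gives
\begin{equation}\label{recip}
\prod_v\sigma_v(\eta)=1\qquad(\eta\in\GG).
\end{equation}

A local field of characteristic zero has $4/|2|$ square classes, where the absolute value is the normalised one. As $K$ has odd degree, the square classes of $\Q_v$ inject into those of $K_v$. Hence
\begin{equation}\label{size}
\#\GG_v=4^{n_v-1}|2|_v^{-2}.
\end{equation}
For $p\notin S$ the valuations define a surjection
\[\GG_p\longrightarrow(\Z/2\Z)^{n_p}/\langle(1,\dots,1)\rangle.\]
Its kernel has order $2^{n_p-1}$ and consists of the classes of units, which we call \emph{unramified}. On considering the three splitting types, one sees that any other class has a representative with valuation $1$ at a prime $\fp$ of norm $p$, and $0$ at the remaining primes above $p$. The prime $\fp$ is unique, and we say that the class is \emph{ramified at $\fp$}.

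Given such a $\fp$, write $K_p=\Q_p\times L$, where the first factor is the completion at $\fp$. For $\eta=(a,b)\in K_p^\times$ with $b$ a unit, define
\[\psi_\fp(\eta)=\left(\frac{N_{L/\Q_p}(b)}p\right).\]
This is multiplicative and is trivial on $\Z_p^\times$. It is non-trivial on $\OO_p^\times$, because $L$ is unramified.

\begin{lemma}\label{symbol}
Let $p\notin S$. If $\eta$ is unramified then $\sigma_p(\eta)=1$. If $\eta=(a,b)$ as above, with $v_p(a)=1$, then
\[\sigma_p(\eta)=\left(\frac{-d_K}p\right)\psi_\fp(\eta).\]
\end{lemma}

\begin{proof}
Since $Q$ is unimodular and $p$ is odd, $\sigma_p(\eta)=1$ exactly when $F_\eta$ is isotropic. In the first case $F_\eta$ is unimodular. In the second it is equivalent to $\langle d_KN(b)\rangle\perp aF'$, where $F'$ is a unimodular binary form whose determinant is $d_KN(b)$ up to a square. This is isotropic if and only if $F'$ is isotropic modulo $p$.
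\end{proof}

\subsection{Local densities}
For $\eta\in\GG_v$ with $\sigma_v(\eta)=1$, choose $\x$ in the corresponding orbit. Let $\mu_{v,\eta}$ be the image of the Haar measure of $G(\Q_v)$ under $g\mapsto H_v(g\x)$. This is a measure on $(0,\infty)$, independent of the choice of $\x$. If $\sigma_v(\eta)=-1$ put $\mu_{v,\eta}=0$. Lemma \ref{orbits} gives
\begin{equation}\label{mellin}
\int_{U(\Q_v)}H_v^{-s}|\omega|_v=2^{1-n_v}\sum_{\eta\in\GG_v}\int t^{-s}\,\mathrm d\mu_{v,\eta}(t),
\end{equation}
which is $\tau_v$ when $s=1$.

\begin{lemma}\label{bad}
For every place $v$, the expression \eqref{mellin} is finite for $s>2/3$.
\end{lemma}

\begin{proof}
It is the integral of $\|D\|_v^{s-1}$ against Peyre's measure on the compact manifold $X(\Q_v)$. By Lemma \ref{geom}(3), $D$ vanishes to order at most $3$ everywhere. By Weierstrass preparation it is locally a unit times a monic polynomial of degree at most $3$ in a suitable coordinate. The integral over that coordinate is uniformly bounded once $s-1>-1/3$.
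\end{proof}

At the good primes we need more precise information.

\begin{lemma}\label{good}
Let $p\notin S$ and $\eta\in\GG_p$. Then $\mu_{p,\eta}=\gamma_p\sum_{k\ge0}A(k)\delta_{p^k}$, where $\delta_t$ is the unit mass at $t$ and
\[(A(0),A(1))=\begin{cases}(1,0),&\eta\text{ unramified},\\(0,1+\sigma_p(\eta)),&\eta\text{ ramified}.\end{cases}\]
Moreover $A(2)\le6$ and $A(k)\ll p^{\lfloor k/2\rfloor}$, uniformly in $p$.
\end{lemma}

\begin{proof}
All unimodular ternary $\Z_p$-lattices of square determinant are isometric, and they are isotropic. Suppose that $\sigma_p(\eta)=1$ and that $\x$ satisfies \eqref{gram}. Taking the span of the coordinates of $g\x$ then identifies $G(\Z_p)\backslash G(\Q_p)$ with the set of lattices $M\subset K_p$ which are self-dual for $F_\eta$. If $\sigma_p(\eta)=-1$ there are no such lattices. So by \eqref{index} the formula holds with $A(k)$ the number of self-dual $M$ for which $[\OO_pM:M]=p^k$. We may assume that $\sigma_p(\eta)=1$.

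The self-dual lattices are the vertices of the $(p+1)$-regular Bruhat--Tits tree of $G(\Q_p)\cong\mathrm{PGL}_2(\Q_p)$. The distance from $M$ to $M_0$ is the least $n$ with $p^nM\subset M_0$. The neighbours $M$ of $M_0$ correspond to the isotropic lines of $M_0/pM_0$, by taking the image of $pM$. Each $M$ is spanned by its isotropic vectors, by Hensel's lemma, since the points of a smooth conic over $\mathbb F_p$ span the plane.

Multiplying $\xi$ by a square, we may suppose that its three conjugates $\xi^{(i)}\in\overline\Q_p$ have valuations $(0,0,0)$ in the unramified case, and $(0,1,1)$ in the ramified case. Put
\[c_i=\max_{y\in M}\bigl(-v_p(y^{(i)})\bigr)\in\Z,\qquad b_i=2c_i-v_p(\xi^{(i)}).\]
Then $\vol(\OO_pM)=p^{c_1+c_2+c_3}$ and $\vol(M)=|N(\xi)|_p^{-1/2}$, whence
\[k=c_1+c_2+c_3-\tfrac12v_p(N(\xi)).\]
A basis of $M$ satisfying \eqref{gram} has $\xi Q(\x)=1$, so every $b_i\ge0$. Each $c_i$ is attained at an isotropic vector $y$, for which $\sum_j\xi^{(j)}(y^{(j)})^2=0$. It follows that the two largest $b_i$ are equal.

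Suppose that $\eta$ is unramified, so that $\OO_p$ is self-dual. The $c_i$ are non-negative and their maximum $n$ is attained twice. Thus $k=0$ only for $M=\OO_p$, the value $k=1$ does not occur, and $M$ lies within distance $n\le k/2$ of $\OO_p$. This gives $A(k)\ll p^{\lfloor k/2\rfloor}$. If $k=2$ then $M$ is a neighbour of $\OO_p$ with some $c_i=0$. The corresponding point of the conic then lies on one of the three lines $y^{(i)}=0$ over $\overline{\mathbb F}_p$, so $A(2)\le6$.

Suppose that $\eta$ is ramified. Now $b_1$ is even while $b_2,b_3$ are odd, so $b_2=b_3>b_1$. Hence
\[c_2=c_3=n,\qquad0\le c_1<n,\qquad k=2n+c_1-1\]
for some $n\ge1$. In particular $k\ne0,2$. We have $k=1$ exactly when $M$ lies between $\OO_p$ and its dual $\xi^{-1}\OO_p$. Such $M$ correspond to the isotropic lines of the form $F'$ modulo $p$ from the proof of Lemma \ref{symbol}. There are two of them, say $M_0$ and $M_0'$, and they are adjacent. In general $p^nM\subset\OO_p\subset M_0\cap M_0'$. So $M$ is within distance $n$ of two adjacent vertices, and therefore within distance $n-1\le(k-1)/2$ of one of them. The bound for $A(k)$ follows.
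\end{proof}

Let $\mu^\flat_{p,\eta}$ be the restriction of $\mu_{p,\eta}$ to $[p^2,\infty)$. For $3/4\le s\le1$ the lemma gives
\begin{equation}\label{tail}
\int t^{-s}\,\mathrm d\mu_{p,\eta}^\flat(t)\ll p^{-2s}+p^{1-3s}+\sum_{k\ge4}p^{k/2-ks}\ll p^{2-4s}.
\end{equation}
By Lemma \ref{symbol}, $\sigma_p$ has mean zero on the $2^{n_p-1}$ classes ramified at a given $\fp$. Hence \eqref{mellin} yields
\begin{equation}\label{taup}
\tau_p=\gamma_p\Bigl(1+\frac{r_p}p\Bigr)+\tau_p^\flat,\qquad
\tau_p^\flat=2^{1-n_p}\sum_{\eta\in\GG_p}\int\frac{\mathrm d\mu^\flat_{p,\eta}(t)}t\ll p^{-2}.
\end{equation}
Thus the product \eqref{peyre} converges absolutely. As $X$ is smooth, $c_H>0$ if and only if $X$ is everywhere locally soluble.

\subsection{Character sums}
A ray class character modulo $m\in\mathbb N$ will mean a character of the narrow ray class group modulo $m\OO_K$, extended by zero to ideals not coprime to $m$. From now on $\mu$ without a subscript is the M\"obius function.

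\begin{lemma}\label{PV}
Let $\Psi$ be a ray class character modulo $m$, and let $w(\fe)$ be either $1$ or $\mu^2(N\fe)$. For $E\ge1$ we have
\[\sum_{N\fe\le E}w(\fe)\Psi(\fe)=\kappa E+O(m^{1/2}E^{6/7}),\]
where $\kappa$ is the residue of $\sum w(\fe)\Psi(\fe)N\fe^{-s}$ at $s=1$. In particular $\kappa=0$ unless $\Psi$ is principal.
\end{lemma}

\begin{proof}
The Dirichlet series is $L(s,\Psi)$ times an Euler product which is holomorphic and uniformly bounded for $\Re s\ge3/4$. Away from the pole, the convexity bound \cite[Ch.~5]{IK} gives
\[L(s,\Psi)\ll\bigl(m(1+|\Im s|)\bigr)^{\frac32\max(0,1-\Re s)+\ep}\]
in this half-plane. Apply Perron's formula truncated at height $V=E^{1/6}$, and move the contour to $\Re s=3/4$. The error is
\[\ll m^{1/2}\bigl(E^{1+\ep}V^{-1}+E^{3/4}V^{1/2}\bigr)\ll m^{1/2}E^{5/6+\ep}.\qedhere\]
\end{proof}

\section{Asymptotics via trace forms}

In this section we sum over the orbits, imposing local conditions at a finite set of places $T\supset S$. Let $P$ be the product of the primes in $T$, and put $\GG_T=\prod_{v\in T}\GG_v$. For $\eta\in\GG$ let $\fn(\eta)$ be the product of the primes $\fp\nmid P$ at which $\eta$ is ramified. Its norm is square-free. For $\ba=(a_v)\in\GG_T$ we study
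\[\Sigma_T(\ba;Y)=\sum_{\substack{\eta\in\GG,\ \eta\mapsto\ba\\N\fn(\eta)\le Y}}\ \prod_{p\mid N\fn(\eta)}(1+\sigma_p(\eta)).\]

\begin{proposition}\label{count}
Suppose that $\sigma_v(a_v)=1$ for all $v\in T$. Then
\[\Sigma_T(\ba;Y)=2\kappa_TY\prod_{v\in T}2^{1-n_v}+O(P^{2/3}Y^{149/150}),\]
uniformly in $T$, $\ba$ and $Y>0$, where
\[\kappa_T=\rho_K\prod_{v\in T}\lambda_v\prod_{p\notin T}\lambda_p\Bigl(1+\frac{r_p}p\Bigr).\]
\end{proposition}

Since $\kappa_T\ll1$, the assertion is trivial for $Y<1$, and we assume that $Y\ge1$.

\subsection{Parametrising the orbits}
The ring $\OO_T=\OO_K[1/P]$ is principal. For each ideal $\fe$ coprime to $P$ choose a generator $\eta_\fe$ of $\fe\OO_T$, multiplicatively in $\fe$. Let $\UU\subset\GG$ be the subgroup of classes which are unramified outside $T$. Every element of $\GG$ is uniquely of the form $u\eta_\fn$, with $u\in\UU$ and $N\fn$ square-free and coprime to $P$.

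A representative of a class in $\UU$ can be multiplied by a rational number so as to have even valuations outside $T$, and then by a square so as to lie in $\OO_T^\times$. If $rc^2\in\OO_T^\times$ with $r\in\Q^\times$, then $r$ has even valuations outside $T$. Therefore
\[\UU=\OO_T^\times/\Z[1/P]^\times\OO_T^{\times2}.\]
By the unit theorem, $\OO_T^\times$ has $\prod_{v\in T}2^{n_v}$ square classes. The group $\Z[1/P]^\times$ has $2^{\#T}$, and these remain distinct in $K$. Using \eqref{size} and the product formula, we obtain
\begin{equation}\label{ratio}
\#\UU=\prod_{v\in T}2^{n_v-1}\ll P^{1/6},\qquad\frac{\#\UU}{\#\GG_T}=\prod_{v\in T}2^{1-n_v}.
\end{equation}
We represent elements of $\UU$ by units of $\OO_T$.

\subsection{Manipulating the sum}
For $\fd\mid\fn=\fn(\eta)$ write $\sigma_\fd(\eta)=\prod_{p\mid N\fd}\sigma_p(\eta)$ and $\psi_\fd=\prod_{\fp\mid\fd}\psi_\fp$. If $\eta\mapsto\ba$, then our hypothesis, Lemma \ref{symbol} and \eqref{recip} give $\sigma_\fn(\eta)=1$. So $\sigma_\fd(\eta)=\sigma_\fe(\eta)$ whenever $\fd\fe=\fn$. The norms of $\fd$ and $\fe$ are coprime, and hence distinct unless $\fn=(1)$. Thus for $\fn\ne(1)$ we have
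\[\prod_{p\mid N\fn}(1+\sigma_p(\eta))=2\sum_{\substack{\fd\fe=\fn\\N\fd<N\fe}}\sigma_\fd(\eta).\]
For $\eta=u\eta_\fd\eta_\fe$, Lemma \ref{symbol} gives
\[\sigma_\fd(\eta)=\left(\frac{-d_K}{N\fd}\right)\psi_\fd(\eta_\fd)\psi_\fd(u)\psi_\fd(\eta_\fe).\]

We detect the condition $\eta\mapsto\ba$ using the characters $\chi$ of $\GG_T$, all of which are real. The sum over $u$ then vanishes unless $\chi\psi_\fd$ is trivial on $\OO_T^\times$. Let $\mathcal D_\chi$ be the set of $\fd$, of square-free norm coprime to $P$, for which it is trivial. For $\fd\in\mathcal D_\chi$ define
\[\Psi_{\chi,\fd}(\fe)=\chi(\eta_\fe)\psi_\fd(\eta_\fe)\]
if $\fe$ is coprime to $PN\fd$, and $\Psi_{\chi,\fd}(\fe)=0$ otherwise. We arrive at
\begin{equation}\label{expand}
\Sigma_T(\ba;Y)=\frac{2\,\#\UU}{\#\GG_T}\sum_\chi\chi(\ba)\sum_{\substack{\fd\in\mathcal D_\chi\\N\fd<\sqrt Y}}\theta(\chi,\fd)R(\chi,\fd)+O(\#\UU),
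\end{equation}
where $\theta(\chi,\fd)=\pm1$, $\theta(1,(1))=1$, and
\[R(\chi,\fd)=\sum_{N\fd<N\fe\le Y/N\fd}\mu^2(N\fe)\Psi_{\chi,\fd}(\fe).\]
The sign $\theta$ contains the spin symbol $\psi_\fd(\eta_\fd)$. Since $\fd$ is the smaller variable, we shall need no cancellation from it.

\begin{lemma}\label{hecke}
The function $\Psi_{\chi,\fd}$ is a ray class character modulo $8PN\fd$. It is principal only if $\chi=1$ and $\fd=(1)$. If $\fd,\fd'\in\mathcal D_\chi$ have different norms, then $\Psi_{\chi,\fd}\Psi_{\chi,\fd'}$ is non-principal.
\end{lemma}

\begin{proof}
The function is multiplicative, and extends to fractional ideals. By the definition of $\mathcal D_\chi$, it may be computed using any generator of $\fe\OO_T$. A totally positive element congruent to $1$ modulo $8PN\fd$ is a square in $K_v$ for $v\in T$ and for $v\mid N\fd$. This proves the first assertion.

Recall that $\psi_\fp$ is non-trivial on $\OO_p^\times$. If $(\chi,\fd)\ne(1,(1))$, weak approximation therefore provides $y\in K^\times$, a unit above each prime dividing $N\fd$, with $\chi(y)\psi_\fd(y)=-1$. The character takes the value $-1$ on the part of $(y)$ coprime to $P$. For the last assertion argue in the same way with $\chi^2\psi_\fd\psi_{\fd'}=\psi_\fd\psi_{\fd'}$, using a prime which divides exactly one of $N\fd$ and $N\fd'$.
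\end{proof}

\subsection{Summing the error terms}
Large ideals $\fd$ are handled by the following estimate.

\begin{lemma}\label{bilinear}
Let $1\le\Delta\le E$ and let $|\beta_\fe|\le1$. For each $\chi$ we have
\[\sum_{\substack{\fd\in\mathcal D_\chi\\N\fd\le2\Delta}}\Bigl|\sum_{N\fe\le E}\beta_\fe\Psi_{\chi,\fd}(\fe)\Bigr|\ll P^{1/2}\Delta^{27/28}E^{1+\ep}.\]
\end{lemma}

\begin{proof}
Call the sum $J$. The fourteenth power of the inner sum has the shape
\[\sum_{N\ff\le E^{14}}\beta'_\ff\Psi_{\chi,\fd}(\ff),\qquad\beta'_\ff\ll E^\ep.\]
There are $O(\Delta)$ ideals $\fd$, so H\"older's inequality gives
\[J^{14}\ll\Delta^{13}E^\ep\sum_{N\ff\le E^{14}}\Bigl|\sum_\fd\alpha_\fd\Psi_{\chi,\fd}(\ff)\Bigr|\]
for certain $\alpha_\fd$ of modulus $1$. By Cauchy's inequality,
\[J^{28}\ll\Delta^{26}E^{14+\ep}\sum_{\fd,\fd'}\Bigl|\sum_{N\ff\le E^{14}}\Psi_{\chi,\fd}(\ff)\Psi_{\chi,\fd'}(\ff)\Bigr|.\]
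There are $O(\Delta^{1+\ep})$ pairs with $N\fd=N\fd'$, and for these the inner sum is $O(E^{14})$. For the other pairs we have a non-principal character to a modulus $O(P\Delta^2)$, by Lemma \ref{hecke}. Lemma \ref{PV} then bounds the inner sum by $O(P^{1/2}\Delta E^{12})$. Since $\Delta\le E$, we conclude that
\[J^{28}\ll\Delta^{26}E^{14+\ep}\bigl(\Delta E^{14}+P^{1/2}\Delta^3E^{12}\bigr)\ll P^{1/2}\Delta^{27}E^{28+\ep}.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{count}}
The Euler product $\prod_{p\notin T}(1+r_pp^{-s})$ has residue $\kappa_T$ at $s=1$. Lemma \ref{PV} therefore gives
\[R(1,(1))=\kappa_TY+O(P^{1/2}Y^{6/7}).\]
By \eqref{ratio} and \eqref{expand} this produces the main term.

Now fix $\chi$ and consider the remaining terms. By Lemmas \ref{PV} and \ref{hecke}, the sum of $|R(\chi,\fd)|$ over those with $N\fd\le Y^{1/5}$ is
\[\ll\sum_{N\fd\le Y^{1/5}}(PN\fd)^{1/2}(Y/N\fd)^{6/7}\ll P^{1/2}Y^{69/70}.\]
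Divide the others into $O(\log2Y)$ ranges $\Delta<N\fd\le2\Delta$, with $Y^{1/5}\le\Delta\le Y^{1/2}$, and put $E=Y/\Delta\ge\Delta$. In $R(\chi,\fd)$ the norm of $\fe$ runs over a subinterval of $[1,E]$. Fourier inversion on $\Z$ shows that
\[|R(\chi,\fd)|\le\int_{-1/2}^{1/2}\min(E,|t|^{-1})\Bigl|\sum_{N\fe\le E}\mu^2(N\fe)e^{2\pi itN\fe}\Psi_{\chi,\fd}(\fe)\Bigr|\,\mathrm dt.\]
By Lemma \ref{bilinear}, each range contributes
\[\ll P^{1/2}Y^{1+\ep}\Delta^{-1/28}\ll P^{1/2}Y^{139/140+\ep}.\]
The total error for each $\chi$ is thus $O(P^{1/2}Y^{149/150})$. Summing over $\chi$ in \eqref{expand} multiplies this by $O(\#\UU)=O(P^{1/6})$, and the proposition follows.\qed

\section{Assembling the pieces}

\subsection{Proof of Theorem \ref{average}}
Put
\[I(B)=\int_{G(\Ad)/G(\Q)}N(H_g,B)\,\mathrm dg.\]
By Lemma \ref{orbits}, $G(\Q)$ acts freely on $U(\Q)$. Choosing a point $\x$ in each orbit and unfolding, we find that
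\[I(B)=\sum_\x\vol\Bigl\{g\in G(\Ad):\prod_vH_v(g_v\x)\le B\Bigr\}.\]
By the Hasse--Minkowski theorem, the orbits are indexed by the $\eta\in\GG$ for which every $\sigma_v(\eta)=1$. For any other $\eta$ one of the measures $\mu_{v,\eta}$ vanishes. When the volumes are expressed through these measures, we may therefore sum over all of $\GG$.

We split each volume according to the finite set
\[T=S\cup\{p\notin S:H_p(g_p\x)\ge p^2\}.\]
Let $p\notin T$. By Lemma \ref{good}, if $\eta$ is unramified at $p$ then the local height is $1$, with measure $\gamma_p$. If $\eta$ is ramified then it is $p$, with measure $\gamma_p(1+\sigma_p(\eta))$. For $\ba\in\GG_T$ let $\nu_{T,\ba}$ be the multiplicative convolution of the measures $\mu_{v,a_v}$ for $v\in S$ and $\mu^\flat_{p,a_p}$ for $p\in T\setminus S$. Then
\begin{equation}\label{unfold}
I(B)=\sum_{T\supset S}\ \prod_{p\notin T}\gamma_p\sum_{\ba\in\GG_T}\int\Sigma_T(\ba;B/t)\,\mathrm d\nu_{T,\ba}(t).
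\end{equation}
The measure $\nu_{T,\ba}$ vanishes unless $\sigma_v(a_v)=1$ for all $v\in T$. Hence Proposition \ref{count} applies to every non-zero term.

Put $s=149/150$. By Lemma \ref{bad} and \eqref{tail}, and since $\#\GG_p\le16$ for $p\notin S$, the error terms contribute
\[\ll B^s\sum_{T\supset S}P^{2/3}\sum_{\ba\in\GG_T}\int t^{-s}\,\mathrm d\nu_{T,\ba}(t)
\ll B^s\prod_{p\notin S}\bigl(1+O(p^{2/3+2-4s})\bigr)\]
to \eqref{unfold}. The product converges, because $2/3+2-4s<-1$.

By \eqref{mellin} and \eqref{taup}, the main terms contribute
\begin{align*}
&2B\rho_K\prod_{v\in S}\lambda_v\tau_v\sum_{T\supset S}\ \prod_{p\in T\setminus S}\lambda_p\tau_p^\flat\prod_{p\notin T}\lambda_p\gamma_p\Bigl(1+\frac{r_p}p\Bigr)\\
&\qquad=2B\rho_K\prod_v\lambda_v\tau_v=2c_HB,
\end{align*}
all sums and products being absolutely convergent. Thus $I(B)=2c_HB+O(B^s)$, and the theorem follows from \eqref{tam}.\qed

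\subsection{Proof of Theorem \ref{bounds}}
Let $\Omega\subset G(\Ad)$ be compact. For all but finitely many $p$ its projection lies in $G(\Z_p)$, which preserves $H_p$. At each other place, $H_v(g_v\x)/H_v(\x)$ is a ratio of two metrics, since $D$ is $G$-invariant. It therefore extends to a positive continuous function on $G(\Q_v)\times X(\Q_v)$. Hence there is a constant $C=C(\Omega)$ such that
\[N(H_g,B/C)\le N(H,B)\le N(H_g,CB)\qquad(g\in\Omega).\]
Take $\Omega$ to be a compact neighbourhood of the identity, and integrate the second inequality over its image in $G(\Ad)/G(\Q)$. Theorem \ref{average} gives $N(H,B)\ll B$.

If $Q$ is anisotropic then $G(\Ad)/G(\Q)$ is compact \cite{Weil}, so we may choose $\Omega$ to map onto it. The first inequality then gives
\[N(H,B)\ge c_HB/C+O(B^{149/150}).\]
Local solubility ensures that $c_H>0$, which completes the proof.\qed

\subsection{Proof of Theorem \ref{main}}
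The height in the theorem comes from the metrics \eqref{index} at every prime, together with
\[H_\infty(\x)=|D(\x)|^{-1}\prod_{i=1}^3\|\x^{(i)}\|_2 .\]
These are invariant under $\mathcal K=G(\R)\times\prod_pG(\Z_p)$. Every positive definite unimodular lattice of rank $3$ is isometric to $\Z^3$; see \cite[Ch.~V]{Serre}. Since $-1$ is an isometry of determinant $-1$, it follows that $G(\Ad)=\mathcal K\,G(\Q)$. Hence $N(H_g,B)=N(H,B)$ for every $g$. As $Q$ is anisotropic we have $U(\Q)=X(\Q)$, and the asymptotic formula follows from Theorem \ref{average}.

It remains to show that $c_H>0$. Bender \cite{Ben} proved that a monic rational polynomial of odd degree, all of whose roots are real, is the characteristic polynomial of a symmetric rational matrix. Apply this to the minimal polynomial of a generator of $K$, and let $\x\in K^3$ be an eigenvector for that generator. Its conjugates are eigenvectors of a symmetric matrix with distinct eigenvalues, so they are mutually orthogonal. Thus $X(\Q)\ne\emptyset$, and $c_H>0$.\qed

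\end{document}
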